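# Absolutely continuous spectrum implies ballistic transport in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every absolutely continuous state of a Jacobi matrix propagates ballistically, with no averaging in time. If the matrix is bounded and has a density of states, we also find the asymptotic velocity. Both results follow from a propagation law for arbitrary canonical Hamiltonian systems.

## 1. Introduction

A Jacobi matrix is an operator on $\ell^2(\mathbb Z)$ of the form
$$(H\psi)(n)=a_n\psi(n+1)+b_n\psi(n)+a_{n-1}\psi(n-1),\qquad a_n>0,\quad b_n\in\mathbb R .$$
We always assume that it is essentially self-adjoint on finitely supported sequences. This is so for a discrete Schrödinger operator with any real potential. Put $\psi_t=e^{-itH}\psi$ and $(X\psi)(n)=n\psi(n)$. The state $\psi$ is said to propagate ballistically if
$$\liminf_{t\to+\infty}\,t^{-p}\sum_n|n|^p|\psi_t(n)|^2>0\qquad\text{for all }p>0.\tag{1}$$
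One speaks of strong ballistic transport if $t^{-1}e^{itH}Xe^{-itH}\psi$ has a nonzero limit.

Let $\ell^2_{ac}$ be the absolutely continuous subspace of $H$, and let $\mu_\psi$ be the spectral measure of $\psi$. The theorem of Guarneri, Combes and Last [15] gives (1) for Cesàro means in time whenever $\psi\not\perp\ell^2_{ac}$. Its proof uses Plancherel's identity in $t$, and leaves room for times at which the wave packet has returned to distance $o(t)$. See [7] for a survey of these notions.

The problem of removing the time average has been solved for particular classes of operators: periodic ones [1], [6], limit-periodic ones with fast periodic approximation [10], and quasi-periodic ones under smallness or reducibility hypotheses [12], [21], [11]. For analytic one-frequency potentials with purely absolutely continuous spectrum, it is solved at the level of transport exponents [22]. Our first theorem solves it for all Jacobi matrices.

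**Theorem 1.** *Let $H$ be a Jacobi matrix. For every $\psi\in\ell^2_{ac}$ and every $c>0$,*
$$\limsup_{t\to+\infty}\sum_{|n|\le ct}|\psi_t(n)|^2\le\sup\{\mu_\psi(E):\ |E|\le2\pi c\}.$$
*Consequently, (1) holds for every $\psi\not\perp\ell^2_{ac}$.*

A bounded Jacobi matrix has density of states $N$ if, for both signs and all $k\ge0$,
$$\frac1n\sum_{j=0}^{n-1}(H^k\delta_{\pm j},\delta_{\pm j})\to\int x^k\,dN(x).$$
Let $N'$ be the density of the absolutely continuous part of the measure $N$. Define
$$V=i[H,X],\qquad Q_t=\frac1t\int_0^te^{isH}Ve^{-isH}\,ds .$$
These operators are uniformly bounded, and $Q_t=t^{-1}(e^{itH}Xe^{-itH}-X)$ on the domain of $X$.

**Theorem 2.** *(a) Let $H$ be a bounded Jacobi matrix with density of states $N$. As $t\to+\infty$, the operators $Q_t$ converge strongly on $\ell^2_{ac}$ to an injective self-adjoint operator $Q$ on $\ell^2_{ac}$. It commutes with $H$, and $|Q|=(\pi N'(H))^{-1}$.*

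*(b) For almost every member of a bounded ergodic family of Jacobi matrices, we also have $Q_t\to0$ strongly on the singular subspace.*

Thus, in the ergodic case, almost surely
$$\lim_{t\to+\infty}\frac{\|X\psi_t\|^2}{t^2}=\int\frac{d\mu_{\psi,ac}(x)}{\pi^2N'(x)^2}$$
for all $\psi$ in the domain of $X$. Strong ballistic transport occurs exactly when $\psi\not\perp\ell^2_{ac}$. Part (a) applies to every almost periodic Jacobi matrix and to its perturbations vanishing at infinity. Together with [2], it gives strong ballistic transport for the subcritical almost Mathieu operator at every frequency and every phase.

In the third theorem, $\mathcal H$ is a Hamiltonian on $\mathbb R_+$. This means a locally integrable function with values in real nonnegative $2\times2$ matrices, such that $\operatorname{tr}\mathcal H>0$ almost everywhere and $\int_0^\infty\operatorname{tr}\mathcal H=\infty$. We exclude the trivial case $\mathcal H_{11}\equiv0$. Let $M$, with columns $\Theta,\Phi$, solve
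$$J\partial_sM(s,z)=z\mathcal H(s)M(s,z),\qquad M(0,z)=I,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\tag{2}$$
Put $\|Y\|_\Delta^2=\int_\Delta\langle\mathcal HY,Y\rangle\,ds$. The Weyl function $m$ is defined in the upper half-plane $\mathbb C^+$ by the condition that $\Psi=\Phi-m\Theta$ has finite norm on $\mathbb R_+$. The spectral measure $\mu=w\,dx+\mu_s$ is the vague limit of $\operatorname{Im}m(x+iy)\,dx$ as $y\to+0$. The eigenfunction expansion
$$(\mathcal Uf)(s)=\frac1{\sqrt\pi}\int f(x)\Theta(s,x)\,d\mu(x)$$
extends to an isometry on $L^2(\mu)$. It carries multiplication by $x$ to the self-adjoint operator of the system. We regard $L^2(w)$ as the absolutely continuous subspace of $L^2(\mu)$, and set
$$\tau_r(x)=w(x)\,\|\Theta(\cdot,x)\|^2_{[0,r]} .$$
This turns out to be the time at which a wave of energy $x$ leaves $[0,r]$.

**Theorem 3.** *Let $\mathcal H$ be a Hamiltonian, $f\in L^2(w)$, and $u_t=\mathcal U(e^{-itx}f)$. For every $\delta\in(0,1)$,*
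$$\|u_t\|^2_{[0,r]}\le\int_{\{\tau_r>(1-\delta)t\}}|f|^2w\,dx+o(1),\qquad 
\|u_t\|^2_{[r,\infty)}\le\int_{\{\tau_r<(1+\delta)t\}}|f|^2w\,dx+o(1)$$
*as $t\to+\infty$, uniformly in $r\ge0$.*

The work closest to Theorem 2 is that of Ge and Kachkovskiy [11]. They found the velocity $(\pi N')^{-1}$ for quasi-periodic operators, on energies where the cocycle is smoothly reducible. The work closest to Theorem 3 is that of Bessonov and Denisov [5], who describe propagation when $\mu$ satisfies the Szegő condition. We know of no earlier proof of Theorems 1–3, although this account may miss very recent preprints on transport.

The method shares two tools with Bessonov's paper [4] on triangular factorization. There, the fact that a dilation of $\mathcal H$ corresponds to a dilation of $m$ gives estimates on all scales at once. Compactness then produces a Hamiltonian whose chain of subspaces is the Paley–Wiener chain. On that chain, multiplication by $e^{-itx}$ acts as a shift. We use dilation and compactness around each energy separately, on intervals of length of order $1/t$.

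The resulting local limit (Lemma 1) is essentially the universality theorem of Eichinger, Lukić and Simanek [9]. The entropy bound of [4] is unavailable without the Szegő condition, and a maximal function takes its place (Lemma 3). The main new step is that wave packets from different energy intervals stay almost orthogonal on $[0,r]$ at a *fixed* time (Lemmas 4 and 5). We prove Theorem 3 first and deduce the other two from it.

## 2. Proofs

We refer to [17, Chapters 3 and 5] for the theory of canonical systems. A Herglotz function is an analytic function in $\mathbb C^+$ with nonnegative imaginary part. Its measure is the vague limit of this imaginary part at the real line.

For $v\in\mathbb C^2$ put $v^\flat=v_1+iv_2$, $v^\sharp=v_1-iv_2$ and $[v]=\operatorname{Im}(v_1\bar v_2)$. Then
$$|v^\flat|^2-|v^\sharp|^2=4[v],\qquad |v^\flat|^2+|v^\sharp|^2=2|v|^2.\tag{3}$$
The group $SL_2(\mathbb R)$, which contains $M(r,x)$ for real $x$, preserves $[v]$ and $\langle Jv,v'\rangle$. Every vector solution $Y$ of the equation in (2) satisfies
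$$[Y(r)]=[Y(0)]+\operatorname{Im}z\,\|Y\|^2_{[0,r]}.\tag{4}$$
Since $\operatorname{Im}m=\operatorname{Im}z\,\|\Psi\|^2_{\mathbb R_+}$, we have $[\Psi(r,z)]\le0$ in $\mathbb C^+$.

The operator $\Pi_r=\mathcal U^*\chi_{[0,r]}\mathcal U$ on $L^2(\mu)$ satisfies $0\le\Pi_r\le1$ and increases with $r$. On compactly supported functions,
$$(\Pi_rf,g)=\iint k_r(x,y)f(x)\overline{g(y)}\,d\mu(x)\,d\mu(y),$$
where
$$k_r(z,z')=\frac1\pi\int_0^r\langle\mathcal H\Theta(s,z),\Theta(s,z')\rangle\,ds=\frac{\langle J\Theta(r,z),\Theta(r,z')\rangle}{\pi(z-\bar z')}.\tag{5}$$
We need two more standard facts.

**(A)** If $g$ is entire and real on $\mathbb R$, then $\operatorname{Im}(gm)(x+iy)\,dx\to g\,d\mu$ vaguely as $y\to+0$. This is Stieltjes inversion.

**(B)** Let $\mathcal H_j$, $\mathcal H$ have unit trace, and let their Weyl functions satisfy $m_j\to m$ locally uniformly in $\mathbb C^+$. Then $\int_0^s\mathcal H_j\to\int_0^s\mathcal H$ and $M_j(s,z)\to M(s,z)$ locally uniformly in $s\ge0$, $z\in\mathbb C$. This combines compactness of the set of such Hamiltonians with de Branges' uniqueness theorem.

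Call a compact set $K\subset\mathbb R$ *regular* if $m(x+iy)$ converges uniformly on $K$, as $y\to+0$, to a function $m(x)$ with $w(x)=\operatorname{Im}m(x)>0$. Then $m$ is continuous on $K$ and $\mu_s(K)=0$. By Egorov's theorem, an increasing sequence of regular sets exhausts $\{w>0\}$ up to a null set. In Lemmas 1–5 we fix a nonempty regular set $K$. For $x\in K$ put
$$G_x=\frac1{w(x)}\begin{pmatrix}1&\operatorname{Re}m(x)\\ \operatorname{Re}m(x)&|m(x)|^2\end{pmatrix}.$$
We have $\det G_x=1$, so $(JG_x)^2=-I$. The vector $(-m(x),1)^T$ is an eigenvector of $-JG_x$ with eigenvalue $i$. Hence the constant Hamiltonian $G_x$ has the constant Weyl function $m(x)$.

**Lemma 1.** *Let $x_j\in K$, $x_j\to x$ and $t_j\to+\infty$. Put $z_j(\zeta)=x_j+\zeta/t_j$ and $\mu_j(E)=t_j\mu(z_j(E))$. Then $\mu_j\to w(x)\,d\zeta$ vaguely. If, moreover, $\tau_{r_j}(x_j)/t_j\to\alpha<\infty$, then*
$$\frac1{t_j}\int_0^{r_j}M(s,x_j)^T\mathcal H(s)M(s,x_j)\,ds\to\alpha G_x,\tag{6}$$
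$$M(r_j,x_j)^{-1}M(r_j,z_j(\zeta))\to\cos(\alpha\zeta)I-\sin(\alpha\zeta)JG_x,\tag{7}$$
$$\frac1{t_j}k_{r_j}(z_j(\zeta),z_j(\zeta'))\to\frac{\sin\alpha(\zeta-\bar\zeta')}{\pi w(x)(\zeta-\bar\zeta')},\tag{8}$$
*locally uniformly in $\zeta,\zeta'\in\mathbb C$.*

**Proof.** The Hamiltonian $\mathcal H^{x_j}=M(\cdot,x_j)^T\mathcal HM(\cdot,x_j)$ has fundamental solution $M(s,x_j)^{-1}M(s,x_j+z)$ and Weyl function $m(x_j+z)$. Its trace is not integrable, since the limit point property does not depend on the spectral parameter.

The dilation $s\mapsto\mathcal H^{x_j}(t_js)$ has Weyl function $m(z_j(\zeta))$ and spectral measure $\mu_j$. By regularity of $K$, these Weyl functions tend to $m(x)$ on the positive imaginary axis. They form a normal family, so they tend to $m(x)$ locally uniformly in $\mathbb C^+$. This proves the assertion about $\mu_j$.

Change the variable so that the dilated Hamiltonian has unit trace, and call the result $\mathcal H_j$. Let $\sigma_j$ be the point corresponding to the original point $r_j$. By (B),
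$$\int_0^\sigma\mathcal H_j\to\sigma G_x/\operatorname{tr}G_x .$$
The nondecreasing functions $\sigma\mapsto w(x_j)\int_0^\sigma(\mathcal H_j)_{11}$ therefore tend to $\sigma/\operatorname{tr}G_x$. Their values at $\sigma_j$ are $\tau_{r_j}(x_j)/t_j$, so $\sigma_j\to\alpha\operatorname{tr}G_x$. Now (B) gives (6) and (7).

To get (8), insert $M(r_j,x_j)^{-1}$ in both arguments of the last inner product in (5) and use (7). The maximum principle justifies division by $\zeta-\bar\zeta'$. $\square$

Observe that $\tau_r\to\infty$ uniformly on $K$ as $r\to\infty$. Indeed, if $\tau_r(x)$ were bounded for some $x\in K$, the choice $r_j=j$, $t_j=\int_0^j\operatorname{tr}\mathcal H^x$ would contradict (6). Uniformity follows from Dini's theorem.

For large $r$, the entry $\mathcal H_{11}$ does not vanish identically on $[0,r]$, and then $k_r(z,z)>0$ for all $z$. The next lemma concerns such $r$. It is a version of Khrushchev's formula [13].

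**Lemma 2.** *There are a matrix $S_r\in SL_2(\mathbb R)$ and a Herglotz function $F_r$ such that $F_r(i)=i$, the measure of $F_r$ is $|S_r\Theta(r,x)|^2d\mu(x)$, and*
$$|S_r\Psi(r,z)|^2\le\frac{(1+|F_r(z)|)^2}{4\pi\operatorname{Im}z\cdot k_r(z,z)},\qquad z\in\mathbb C^+.\tag{9}$$

**Proof.** By (4), the ratio of the entries of $\Theta(r,i)$ lies in $\mathbb C^+$. Choose $S_r$ that moves this ratio to $i$. Put
$$A=S_r\Theta(r,\cdot),\qquad B=S_r\Psi(r,\cdot),\qquad F_r=-A_1B_1-A_2B_2 .$$
Then $A^\sharp(i)=0$. Since $A_1B_2-A_2B_1=1$, we have
$$A^\flat B^\sharp=-(F_r+i),\qquad A^\sharp B^\flat=-(F_r-i).$$
In $\mathbb C^+$ we have $[A]\ge0\ge[B]$, so (3) gives $|F_r-i|\le|F_r+i|$. Thus $F_r$ is Herglotz, and $F_r(i)=i$.

The function $F_r-m(A_1^2+A_2^2)$ is entire and real on $\mathbb R$, so (A) identifies the measure of $F_r$. Finally,
$$|B|\le|B^\sharp|=\frac{|F_r+i|}{|A^\flat|},\qquad |A^\flat|^2\ge4[A]=4\pi\operatorname{Im}z\cdot k_r(z,z).\qquad\square$$

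Put $F_r^*(x)=\sup_{0<y\le1}|F_r(x+iy)|$. The Poisson representation of $\operatorname{Im}F_r$ gives
$$\int_{[x-y,x+y]}|S_r\Theta(r,\cdot)|^2d\mu\le2\pi y\,F_r^*(x),\qquad0<y\le1.\tag{10}$$

**Lemma 3.** *There are $r_0$ and $C_K$ such that for all $r\ge r_0$, $L\ge1$ and $x\in K$,*
$$|K\cap\{F_r^*>L\}|\le C_KL^{-1/2},\qquad\|S_rM(r,x)\|^2\le C_KF_r^*(x).$$

**Proof.** The function $\operatorname{Re}\sqrt{-iF_r}$ is positive and harmonic. It equals $1$ at $i$ and is at least $\sqrt{|F_r|/2}$. The first inequality follows from the weak type estimate for its vertical maximal function.

If the second inequality fails for every choice of $r_0$ and $C_K$, there are $r_j\to\infty$ and $x_j\to x$ in $K$ such that the matrices $T_j=S_{r_j}M(r_j,x_j)$ satisfy $\|T_j\|^2/F^*_{r_j}(x_j)\to\infty$. Apply Lemma 1 with $t_j=\tau_{r_j}(x_j)$ and $\alpha=1$. The vectors
$$Y_j(\zeta)=M(r_j,x_j)^{-1}\Theta(r_j,z_j(\zeta))$$
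tend to $\cos\zeta\,e_1-\sin\zeta\,JG_xe_1$, where $e_1=(1,0)^T$. Since $e_1$ and $JG_xe_1$ are linearly independent, the matrices $\int_{[-1,1]}Y_jY_j^T\,d\mu_j$ have a positive definite limit. By (10), for some $c>0$ and all large $j$,
$$c\|T_j\|^2\le\int_{[-1,1]}|T_jY_j|^2d\mu_j\le2\pi F^*_{r_j}(x_j).$$
This is a contradiction. $\square$

We now introduce wave packets. Fix $\delta\in(0,1)$, $L\ge1$ and $\varepsilon\in(0,1/4)$. Fix also a smooth function $0\le\eta\le1$ with support $[\varepsilon,1-\varepsilon]$, equal to $1$ on $[2\varepsilon,1-2\varepsilon]$. For $t>0$ and $r\ge r_0$, put
$$K^-=\{x\in K:F_r^*(x)\le L,\ \tau_r(x)\le(1-\delta)t\},\qquad\Pi^-=\Pi_r,$$
$$K^+=\{x\in K:F_r^*(x)\le L,\ \tau_r(x)\ge(1+\delta)t\},\qquad\Pi^+=1-\Pi_r .$$
For an interval $I$ with left endpoint $c_I$, define
$$e_I(x)=e^{-itx}\,\eta\Big(\frac{x-c_I}{|I|}\Big),\qquad\|\varphi\|_{C^1(I)}=\sup_{\operatorname{supp}e_I}\big(|\varphi|+|I||\varphi'|\big).$$
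In Lemmas 4 and 5, the constants $C$ may depend on $\mathcal H,K,\delta,L,\eta$, but not on $R$, $r$ or $t$. The next lemma contains the main estimate.

**Lemma 4.** *For every $R\ge1$ there is $t_R\ge R$ with the following property. If $t\ge t_R$, $r\ge r_0$, and an interval $I$ of length $R/t$ meets $K^\pm$, then*
$$(\Pi^\pm e_I,e_I)\le C|I|/R,\tag{11}$$
*and, for every $\varphi$ of class $C^1$ on $\operatorname{supp}e_I$,*
$$\Big|\int\varphi\,e_I\,S_r\Theta(r,\cdot)\,d\mu\Big|\le C\|\varphi\|_{C^1(I)}\,|I|/R.\tag{12}$$

**Proof.** Fix $R$ and the sign. Take arbitrary sequences $t_j\to\infty$, $r_j\ge r_0$ and $I_j$ as in the statement, points $x_j\in I_j\cap K^\pm$, and functions with $\|\varphi_j\|_{C^1(I_j)}\le1$. It suffices to find a subsequence along which both left-hand sides, divided by $|I_j|$, have upper limit at most $C/R$.

We may assume that $x_j\to x$, that $(x_j-c_{I_j})/|I_j|\to b$, and that $\tau_{r_j}(x_j)/t_j\to\alpha\in[0,\infty]$. Note that $|\alpha-1|\ge\delta$. By the Arzelà–Ascoli theorem, we may also assume that $\varphi_j(c_{I_j}+|I_j|s)\to\varphi(s)$ uniformly on $[\varepsilon,1-\varepsilon]$, where $|\varphi|\le1$ and $\varphi$ is $1$-Lipschitz. Then, uniformly in real $\zeta$,
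$$e^{it_jx_j}e_{I_j}(z_j(\zeta))\to e^{-i\zeta}\eta(b+\zeta/R).$$

We first prove (11). Let $\hat\eta$ be the unitary Fourier transform of $\eta$. If $\alpha<\infty$, Lemma 1 and the identity $\frac{\sin\alpha\zeta}{\pi\zeta}=\frac1{2\pi}\int_{-\alpha}^\alpha e^{is\zeta}ds$ give
$$\frac{(\Pi_{r_j}e_{I_j},e_{I_j})}{|I_j|}\to w(x)\int_{R(1-\alpha)}^{R(1+\alpha)}|\hat\eta|^2,\qquad\frac{\|e_{I_j}\|^2}{|I_j|}\to w(x)\int_{\mathbb R}|\hat\eta|^2 .$$
For the sign minus we have $\alpha\le1-\delta$. For the sign plus, we decrease $r_j$, in this step only, until $\tau_{r_j}(x_j)=(1+\delta)t_j$. This only increases $\Pi^+$. In both cases the upper limit is at most
$$w(x)\int_{|s|\ge R\delta}|\hat\eta(s)|^2ds\le C/R.$$

Next we prove (12) for $\alpha<\infty$. By Lemma 3, we may assume that $S_{r_j}M(r_j,x_j)\to T$, with $\|T\|^2\le C_KL$. Put $v=\frac12(e_1+iJG_xe_1)$. By (7), the left-hand side of (12), divided by $|I_j|$, tends to
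$$w(x)\,\Big|\int\varphi(s)\eta(s)\Big(e^{iR(\alpha-1)(s-b)}\,Tv+e^{-iR(\alpha+1)(s-b)}\,T\bar v\Big)ds\Big| .$$
Since $|\alpha\pm1|\ge\delta$, one integration by parts bounds this by $C/R$.

Finally, let $\alpha=\infty$. It suffices to show that the vector measures
$$d\lambda_j(\zeta)=S_{r_j}\Theta(r_j,z_j(\zeta))\,d\mu_j(\zeta)$$
tend to zero vaguely. Their variations are locally uniformly bounded, by (10) and the Cauchy–Schwarz inequality. So it is enough to prove convergence to zero in the sense of distributions.

Given $\alpha'<\infty$, choose $r_j'\le r_j$ with $\tau_{r_j'}(x_j)=\alpha't_j$. For these $r'_j$ and $\zeta=\zeta'$, the limit in (8) is at least $\alpha'/(\pi w(x))$. Since $k_r(z,z)$ increases with $r$ and $\alpha'$ is arbitrary,
$$t_j^{-1}k_{r_j}(z_j(\zeta),z_j(\zeta))\to\infty$$
uniformly on bounded subsets of $\mathbb C$.

The Herglotz functions $F_{r_j}(z_j(\zeta))$ have modulus at most $L$ at $\zeta=i$. Hence they are $O(1/\operatorname{Im}\zeta)$ on bounded subsets of $\mathbb C^+$, uniformly in $j$. By (9), the analytic functions $B_j(\zeta)=S_{r_j}\Psi(r_j,z_j(\zeta))$ satisfy
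$$|B_j(\zeta)|\le o(1)\,(\operatorname{Im}\zeta)^{-3/2}$$
uniformly on such sets. Their second primitives, vanishing to second order at $i$, therefore tend to zero uniformly on every rectangle $[-D,D]\times(0,1]$. Integrating by parts twice, we see that the distributional boundary values of $B_j$ tend to zero. By (A), the imaginary part of the boundary value of $B_j$ is $-\lambda_j$. $\square$

**Lemma 5.** *Let $t\ge t_R$, $r\ge r_0$, $\ell=R/t$ and $I_n=[n\ell,(n+1)\ell)$. Let $\Lambda$ be the set of $n$ for which $I_n$ meets $K^\pm$. If $g=\sum_{n\in\Lambda}c_ne_{I_n}$ with $|c_n|\le1$, then $(\Pi^\pm g,g)\le C/R$.*

**Proof.** We have $\ell\cdot\#\Lambda\le\operatorname{diam}K+2$. By (11), the diagonal terms contribute at most $C/R$.

The functions $e_{I_n}$ have disjoint supports, so the off-diagonal terms for $\Pi_r$ and $1-\Pi_r$ differ only in sign. Put $d\nu_n=c_ne_{I_n}S_r\Theta(r,\cdot)\,d\mu$. By (5), we have to estimate
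$$\frac1\pi\sum_{n\ne n'}\iint\frac{\langle J\,d\nu_n(x),d\nu_{n'}(y)\rangle}{x-y}.$$
On $\operatorname{supp}e_{I_n}\times\operatorname{supp}e_{I_{n'}}$ write
$$\frac1{x-y}=\frac1{\ell(n-n')}+\rho_{nn'}(x,y).$$
The supports are at least $2\varepsilon\ell$ apart, so
$$|\partial_x^k\partial_y^l\rho_{nn'}|\le C\ell^{-1-k-l}|n-n'|^{-2},\qquad k,l\in\{0,1\}.$$
By (12), $|\nu_n(\mathbb R)|\le C\ell/R$. Hilbert's inequality says that the matrix $(1/(n-n'))_{n\ne n'}$ has norm $\pi$ on $\ell^2(\mathbb Z)$. So the first part of the kernel contributes at most
$$\ell^{-1}\sum_n|\nu_n(\mathbb R)|^2\le C/R^2 .$$
Applying (12) in each variable, we bound the term with $\rho_{nn'}$ by $C\ell R^{-2}|n-n'|^{-2}$. These terms also sum to at most $C/R^2$. $\square$

We turn to Jacobi matrices. Let $H_+$ be the restriction of $H$ to $n\ge0$. Let $p_n$, $q_n$ be its polynomials of the first and second kind, with $p_0=1$, $q_0=0$, $q_1=1/a_0$. The associated Hamiltonian is
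$$\mathcal H(s)=\xi_n\xi_n^T\quad\text{for }n\le s<n+1,\qquad\xi_n=(p_n(0),-q_n(0))^T .$$
It satisfies $\xi_n^TM(s,z)=(p_n(z),-q_n(z))$ for $n\le s\le n+1$. Its Weyl function is $((H_+-z)^{-1}\delta_0,\delta_0)$; see [17, Chapter 5].

The formula $\psi(n)=\pi^{-1/2}\int fp_n\,d\mu$ defines a unitary map of $L^2(\mu)$ onto $\ell^2(\mathbb Z_+)$ that carries multiplication by $x$ to $H_+$. We have
$$\|\mathcal Uf\|^2_{[0,n]}=\sum_{j<n}|\psi(j)|^2,\qquad\tau_n=w\sum_{j<n}p_j^2,\qquad\int\tau_n\,dx\le\pi n.\tag{13}$$
The same applies, after reflection, to the restriction $H_-$ of $H$ to $n<0$.

Versions of the last lemma are known for regular measures [20], [19] and for ergodic matrices [3]. The proof uses a monotonicity argument in the spirit of Deift and Simon [8], and ends as in [19].

**Lemma 6.** *Let $H$ be bounded with density of states $N$. Then $\tau_n/n\to\pi N'$ in measure on $\{w>0\}$.*

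**Proof.** Fix a point $x$ of a regular set and $y>0$. Put $t=\tau_{n+1}(x)$ and
$$Y(z)=M(n+1,x)^{-1}M(n+1,z)(1,-i)^T .$$
By (4), $[Y]\ge1$ in $\mathbb C^+$. By (3), the function $h=\log|Y^\flat|$ is positive and harmonic there, and $|Y|\le e^h$. In particular, $h(x+is)/s$ is nonincreasing in $s>0$.

For fixed $D>0$, formula (7) with $\alpha=1$ gives $\limsup_nh(x+iD/t)\le D+C_x$. Since $D$ is arbitrary, monotonicity yields
$$h(x+iy)\le(y+o(1))\,t .$$
Next, $p_n(z)+iq_n(z)=(p_n(x),-q_n(x))\,Y(z)$, and $p_n(x)^2+q_n(x)^2=O(t)$ by (6). Also $|p_n|\le|p_n+iq_n|$ in $\mathbb C^+$, because $-q_n/p_n$ is Herglotz. Hence
$$\log|p_n(x+iy)|\le(y+o(1))\,\tau_{n+1}(x).\tag{14}$$

The identity $\operatorname{Im}z\sum_{j<n}|p_j(z)|^2=a_{n-1}\operatorname{Im}(p_n\overline{p_{n-1}})$ gives $|p_n(z)|\ge\operatorname{Im}z/\|H\|$, since the sum is at least $\max(1,|p_{n-1}|^2)\ge|p_{n-1}|$.

The zeros of $p_n$ are the eigenvalues of the $n\times n$ truncation of $H_+$. Truncation changes only boundedly many diagonal entries of each fixed power of the matrix. Therefore the normalized zero counting measures tend weakly to $N$, and so do the measures $\frac1{\pi n}\sum_{j<n}p_j^2\,d\mu$. For $0<y'<y$ we obtain
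$$\liminf_n\frac{\log|p_n(x+iy)|}n\ge\lim_n\frac1n\log\frac{|p_n(x+iy)|}{|p_n(x+iy')|}=\int_{y'}^y\!\int\frac{s\,dN(x')}{(x-x')^2+s^2}\,ds .$$
Combine this with (14), let $y'\to0$, divide by $y$, and let $y\to0$. By Fatou's theorem on Poisson integrals,
$$\liminf_n\tau_n(x)/n\ge\pi N'(x)\quad\text{almost everywhere on }\{w>0\}.$$

Let $K$ be a regular set that is null for the singular part of $N$. By dominated convergence, $(\pi N'-\tau_n/n)_+\to0$ in $L^1(K)$. By weak convergence,
$$\limsup_n\int_K\frac{\tau_n}n\,dx\le\pi N(K)=\pi\int_KN'dx .$$
Thus $\tau_n/n\to\pi N'$ in $L^1(K)$. Such sets $K$ exhaust the bounded set $\{w>0\}$ up to a null set. $\square$

**Proof of Theorem 3.** The norms and integrals in the statement are quadratic forms in $f$ of norm at most one. By density and homogeneity, we may assume that $f=f_0\chi_K$, where $K$ is regular, $f_0\in C_c(\mathbb R)$ and $|f_0|\le1$. Put $f_t=e^{-itx}f$.

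Let $r\ge r_0$. In Lemma 5 take $c_n=f_0(n\ell)$. Then $e^{itx}g=f_0\chi+o(1)$ uniformly, where $\chi=\sum_{n\in\Lambda}|e_{I_n}|$. The function $\chi$ has three properties:

- it takes values in $[0,1]$;
- it vanishes outside the $\ell$-neighbourhood of $K$, whose $\mu$-measure tends to $\mu(K)$;
- it equals $1$ on $K^\pm$ outside a set of length at most $4\varepsilon(\operatorname{diam}K+2)$.

On $K$ we have $\mu=w\,dx$ with $w$ bounded. Hence
$$\|f_t-g\|^2_{L^2(\mu)}\le\int_{K\setminus K^\pm}|f|^2w\,dx+C'_K\varepsilon+o(1),$$
uniformly in $r$, where $C_K'$ does not depend on $\varepsilon$, $L$ or $R$.

Let $\mathcal I^-$ and $\mathcal I^+$ denote the first and the second integral in the statement. Since $0\le\Pi^\pm\le1$, Lemmas 3 and 5 give, with a larger $C'_K$,
$$(\Pi^\pm f_t,f_t)^{1/2}\le\|f_t-g\|+(\Pi^\pm g,g)^{1/2}\le\Big(\mathcal I^\pm+C'_K(L^{-1/2}+\varepsilon)+o(1)\Big)^{1/2}+\Big(\frac CR\Big)^{1/2}.$$
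Let first $t\to\infty$, then $R\to\infty$, and then $L\to\infty$ and $\varepsilon\to0$. This proves both inequalities uniformly in $r\ge r_0$.

For $r<r_0$ and large $t$ we have $\mathcal I^-=0$ and $\mathcal I^+=\|f\|^2$, because $\tau_{r_0}$ is bounded on $K$. The first inequality then follows from the case $r=r_0$, and the second is trivial. $\square$

**Proof of Theorem 2.** The operators $H$ and $H_0=H_-\oplus H_+$ differ by an operator of rank two. By the Kato–Rosenblum theorem [16, Theorem XI.8], there is a unitary map $W$ of $\ell^2_{ac}$ onto the absolutely continuous subspace of $H_0$ that intertwines $H$ with $H_0$ and satisfies
$$\|\psi_t-e^{-itH_0}W\psi\|\to0,\qquad t\to+\infty.\tag{15}$$
This does not require $H$ to be bounded.

(a) For finitely supported $\psi$, the power series of the exponential gives $|\psi_t(n)|\le C_\psi e^{e\|H\|t-|n|}$. Put $c_0=3\|H\|$, and take $\phi\in C_c(\mathbb R)$ with $\phi(s)=s$ for $|s|\le c_0$. By density,
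$$\chi_{\{|X|\ge c_0t\}}e^{-itH}\to0,\qquad Q_t-e^{itH}\phi(X/t)e^{-itH}\to0\tag{16}$$
strongly. The first relation also holds for $H_\pm$.

Put $\beta=1/(\pi N')$, so that $0<\beta\le\infty$ almost everywhere, and consider $H_+$. By Lemma 6, $\tau_{\lceil ct\rceil}/t\to c/\beta$ in measure on $\{w>0\}$ for each $c>0$. Apply Theorem 3 and let $\delta\to0$. We find that, for $f\in L^2(w)$:

- if $f$ is supported in $\{\beta>c\}$, the mass of the evolved state in $\{n<ct\}$ tends to zero;
- if $f$ is supported in $\{\beta<c\}$, its mass in $\{n\ge ct\}$ tends to zero.

The first statement and (16) show that $\beta\le c_0$ almost everywhere on $\{w>0\}$. For all but countably many $c$ the set $\{\beta=c\}$ is null, and then
$$e^{itH_+}\chi_{\{X<ct\}}e^{-itH_+}\to\chi_{\{\beta<c\}}(H_+)$$
strongly on the absolutely continuous subspace of $H_+$.

Approximating $\phi$ uniformly by step functions, we get $e^{itH_+}\phi(X/t)e^{-itH_+}\to\beta(H_+)$ on that subspace. For $H_-$ the limit is $-\beta(H_-)$. By (15) and (16), $Q_t$ converges strongly on $\ell^2_{ac}$ to
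$$Q=W^*\big((-\beta(H_-))\oplus\beta(H_+)\big)W .$$
This operator commutes with $H$, and $|Q|=\beta(H)$ is injective.

(b) The family $H_\omega$ belongs to the von Neumann algebra $\mathcal M$ of essentially bounded, measurable, shift-covariant families of operators on $\ell^2(\mathbb Z)$. This algebra has the faithful normal tracial state $\operatorname{Tr}B=\mathbb E(B_\omega\delta_0,\delta_0)$. The automorphisms $\gamma_t(B)=e^{itH}Be^{-itH}$ preserve it.

By the mean ergodic theorem in $L^2(\mathcal M,\operatorname{Tr})$, the operators $Q_t$ have one and the same limit $\tilde Q\in\mathcal M$ as $t\to+\infty$ and as $t\to-\infty$. It is self-adjoint and commutes with $H$. Complex conjugation of matrix entries takes $Q_t$ to $-Q_{-t}$, so it takes $\tilde Q$ to $-\tilde Q$.

We use Lance's ergodic theorem [14]. It states that if an automorphism $\gamma$ preserves a faithful normal state, then for each element $B$ and each $\varepsilon>0$ there is a projection $P$ of state greater than $1-\varepsilon$ such that
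$$\Big\|\Big(\frac1n\sum_{j<n}\gamma^j(B)-\hat B\Big)P\Big\|\to0,$$
where $\hat B$ is the mean ergodic limit.

Take $\gamma=\gamma_1$ and $B=Q_1$. We obtain projections $P^{(k)}$ with $\operatorname{Tr}(1-P^{(k)})<2^{-k}$ and $\|(Q_n-\tilde Q)P^{(k)}\|\to0$. By summability and covariance, almost surely $P^{(k)}_\omega\delta_j\to\delta_j$ for all $j$. The operators $Q_t$ are uniformly bounded and $\|Q_t-Q_{\lfloor t\rfloor}\|=O(1/t)$. Hence, almost surely, $Q_{t,\omega}\to\tilde Q_\omega$ strongly.

By Kac's theorem [18], the singular part of a Jacobi matrix has simple spectrum. On the singular subspace, $\tilde Q_\omega$ is therefore a real function of $H_\omega$, and so is unchanged by complex conjugation. Since conjugation also reverses its sign, it vanishes there. $\square$

**Proof of Theorem 1.** Write $W\psi=\psi^-\oplus\psi^+$, with $W$ as in (15). The spectral measures $\mu^\pm$ of $\psi^\pm$ for $H_\pm$ satisfy $\mu^-+\mu^+=\mu_\psi$.

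Put $n=\lfloor ct\rfloor+1$, and let $E_\pm$ be the set $\{\tau_n>(1-\delta)t\}$ for $H_\pm$. By (13) and Chebyshev's inequality,
$$|E_-\cup E_+|\le\frac{2\pi n}{(1-\delta)t}.$$
By (15) and Theorem 3,
$$\sum_{|j|\le ct}|\psi_t(j)|^2\le\mu^-(E_-)+\mu^+(E_+)+o(1)\le\mu_\psi(E_-\cup E_+)+o(1).$$
Since $\mu_\psi$ is absolutely continuous, the function $s\mapsto\sup_{|E|\le s}\mu_\psi(E)$ is continuous and vanishes at zero. Letting $t\to\infty$ and then $\delta\to0$ proves the inequality.

Now let $\psi$ have a nonzero projection $\varphi$ onto $\ell^2_{ac}$. Then
$$\|\varphi\|^2=(\psi_t,\varphi_t)\le\|\chi_{\{|X|>ct\}}\psi_t\|\,\|\varphi\|+\|\psi\|\,\|\chi_{\{|X|\le ct\}}\varphi_t\| .$$
If $c$ is small enough, the last term is at most $\|\varphi\|^2/2$ for all large $t$. For these $t$,
$$\sum_n|n|^p|\psi_t(n)|^2\ge\tfrac14(ct)^p\|\varphi\|^2,$$
which gives (1). $\square$

## References

1. J. Asch, A. Knauf, Motion in periodic potentials, *Nonlinearity* 11 (1998).
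2. A. Avila, The absolutely continuous spectrum of the almost Mathieu operator, arXiv:0810.2965.
3. A. Avila, Y. Last, B. Simon, Bulk universality and clock spacing of zeros for ergodic Jacobi matrices with absolutely continuous spectrum, *Anal. PDE* 3 (2010).
4. R. V. Bessonov, Wiener–Hopf operators admit triangular factorization, arXiv preprint, May 2018.
5. R. Bessonov, S. Denisov, Szegő condition, scattering, and vibration properties of Krein strings, *Invent. Math.* 234 (2023).
6. D. Damanik, M. Lukić, W. Yessen, Quantum dynamics of periodic and limit-periodic Jacobi and block Jacobi matrices with applications to some quantum many body problems, *Comm. Math. Phys.* 337 (2015).
7. D. Damanik, T. Malinovitch, G. Young, What is ballistic transport?, arXiv preprint, 2024.
8. P. Deift, B. Simon, Almost periodic Schrödinger operators, III, *Comm. Math. Phys.* 90 (1983).
9. B. Eichinger, M. Lukić, B. Simanek, An approach to universality using Weyl $m$-functions, arXiv:2108.01629.
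10. J. Fillman, Ballistic transport for limit-periodic Jacobi matrices with applications to quantum many-body problems, *Comm. Math. Phys.* 350 (2017).
11. L. Ge, I. Kachkovskiy, Ballistic transport for one-dimensional quasiperiodic Schrödinger operators, *Comm. Pure Appl. Math.* 76 (2023).
12. I. Kachkovskiy, On transport properties of isotropic quasiperiodic XY spin chains, *Comm. Math. Phys.* 345 (2016).
13. S. Khrushchev, Schur's algorithm, orthogonal polynomials, and convergence of Wall's continued fractions in $L^2(\mathbb T)$, *J. Approx. Theory* 108 (2001).
14. E. C. Lance, Ergodic theorems for convex sets and operator algebras, *Invent. Math.* 37 (1976).
15. Y. Last, Quantum dynamics and decompositions of singular continuous spectra, *J. Funct. Anal.* 142 (1996).
16. M. Reed, B. Simon, *Methods of Modern Mathematical Physics, III*, Academic Press, 1979.
17. C. Remling, *Spectral Theory of Canonical Systems*, De Gruyter, 2018.
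18. B. Simon, On a theorem of Kac and Gilbert, *J. Funct. Anal.* 223 (2005).
19. B. Simon, Weak convergence of CD kernels and applications, *Duke Math. J.* 146 (2009); arXiv:0707.2578.
20. V. Totik, Asymptotics for Christoffel functions for general measures on the real line, *J. Anal. Math.* 81 (2000).
21. Z. Zhao, Ballistic motion in one-dimensional quasi-periodic discrete Schrödinger equation, *Comm. Math. Phys.* 347 (2016).
22. Z. Zhang, Z. Zhao, Ballistic transport and absolute continuity of one-frequency Schrödinger operators, *Comm. Math. Phys.* 351 (2017).
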